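\documentclass[11pt,twoside,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
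\newcommand{\si}{\sigma}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sub}{\subset}
\newcommand{\ov}{\overline}

\begin{document}

\title{Lie groups in products of trees and in $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the connected Lie groups, and with them the polycyclic
groups, that embed quasi-isometrically into a finite product of trees.
Up to quasi-isometry they are the subdirect products of hyperbolic Lie
groups. We also determine the strictly larger class of those that embed
into $L^1$.
\end{abstract}

\section{Introduction}

A Lie group is {\em triangulable} if it is isomorphic to a closed
connected group of real upper triangular matrices. Every connected Lie
group, with a left invariant Riemannian metric, is quasi-isometric to a
triangulable one \cite[Section~6]{Co1}. So is every polycyclic group,
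being virtually a uniform lattice in a connected Lie group \cite{Ra}.
By a {\em Heintze group} we mean a group $U\rtimes\R$, where $U\ne1$ is
simply connected nilpotent and $\R$ acts through a derivation whose
eigenvalues are real and positive. Such a group carries a left invariant
metric of negative curvature \cite{He}.

\begin{thm}\label{thm:trees} For a triangulable Lie group $G$ with Lie
algebra $\fg$, the following are equivalent.
\begin{itemize}
\item[(1)] $G$ embeds quasi-isometrically into a finite product of
binary trees.
\item[(2)] $G$ embeds quasi-isometrically into a finite product of
Gromov hyperbolic spaces.
\item[(3)] The homomorphisms of $G$ onto $\R$ and onto Heintze groups
separate the points of $G$.
\item[(4)] $\fg=\fa\ltimes(\fu_1\oplus\dots\oplus\fu_m)$, where $\fa$ is
abelian, the $\fu_j$ are commuting ideals, and $v\in\fa$ acts on $\fu_j$
as $\chi_j(v)D_j$. Here $\chi_j\in\fa^*$ is nonzero and $D_j$ is a
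derivation of $\fu_j$ with positive eigenvalues.
\end{itemize}
In case {\rm (4)}, $\dim G+m-r$ binary trees suffice, where $r$ is the
dimension of the span of $\chi_1,\dots,\chi_m$.
\end{thm}

The spaces in (2) need not be proper, and the embedding need not respect
the group structure in any way. The conclusion is nevertheless algebraic:
if there is an embedding, then there is one which is a homomorphism into
a product of hyperbolic groups.

The embeddings into trees come from the following result of Buyalo and
Schroeder \cite[Theorems~1.2 and 1.3]{BS}, see also \cite{BDS}, \cite{BL}.
We state the case that we need. The boundary of such a manifold is
doubling by \cite{BoS}.

\begin{thm}\label{thm:bs} A simply connected homogeneous Riemannian
manifold of negative curvature and dimension $k$ embeds
quasi-isometrically into the product of $k$ binary trees.
\qed
\end{thm}

Embeddings into products of trees have since been found for many groups
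that are not hyperbolic, see for example \cite{MS}, \cite{Hu}.
Theorem~\ref{thm:trees} says that among Lie groups, Theorem~\ref{thm:bs}
already accounts for all of them.

A product of trees embeds into $L^1$, and our second result treats this
larger target. Let $\fr$ be the intersection of the lower central series
of $\fg$. The subgroup $R=\exp\fr$ is the {\em exponential radical} of
$G$. Fix a Cartan subalgebra $\fh\sub\fg$. For a line $L\sub\fh^*$, let
$\fr_L$ be the subalgebra generated by the root spaces $\fg_\al$ with
$0\ne\al\in L$, see sect.~\ref{subsect:triang}.

\begin{thm}\label{thm:l1} For a triangulable Lie group $G$, the following
are equivalent.
\begin{itemize}
\item[(1)] $G$ embeds quasi-isometrically into $L^1$.
\item[(2)] $G/R$ is abelian, the $\fr_L$ are ideals, and
$\fr=\bigoplus_L\fr_L$.
\item[(3)] $G/R$ is abelian, and the homomorphisms of $G$ onto
triangulable groups $N\rtimes\R$ with $N$ nilpotent separate the points
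of $G$.
\end{itemize}
\end{thm}

The closest earlier classification is due to Cornulier \cite{Co1}:
a triangulable group embeds quasi-isometrically into a CAT(0) space if
and only if $G/R$ is abelian. The obstruction there comes from nilpotent
groups \cite{Pau}. For the target $L^1$, the nilpotent case was settled by
Cheeger and Kleiner \cite{CK1} for the Heisenberg group, and by
Eriksson-Bique, Gartland, Le~Donne, Naples and Nicolussi Golo in general.
We use their theorem \cite{EGLNN}.

\begin{thm}\label{thm:carnot} A Carnot group that admits a bilipschitz
embedding into $L^1$ is abelian.
\qed
\end{thm}

The three classes of groups, those that embed into products of trees, into
$L^1$ and into CAT(0) spaces, are different. This is shown by the following
examples. Their failure to embed into products of trees can be read off from
Propositions~\ref{pro:commute} and \ref{pro:noshear}.

Consider the algebra with basis $a,x,y,z$ and brackets $[a,x]=x$,
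$[a,y]=-y$, $[x,y]=z$. The corresponding group contains as lattices
extensions of the integer Heisenberg group by Anosov automorphisms. These
polycyclic groups embed into $L^1$, but into no finite product of
hyperbolic spaces. Their quotients by the center are lattices in
$\operatorname{Sol}$ and embed into a product of four binary trees.

Next, take $M\in SL_2(\Z)$ of trace $>2$, and let $\Z^2$ act on $\Z^4$ by
$$\begin{pmatrix}M&0\\0&M\end{pmatrix}\quad\text{and}\quad
  \begin{pmatrix}I&kI\\0&I\end{pmatrix}.$$
All the groups $\Gamma_k=\Z^4\rtimes\Z^2$ embed into $L^1$, and their
asymptotic cones are bilipschitz equivalent by \cite{Co2}. However,
$\Gamma_k$ embeds into a finite product of trees only for $k=0$. So
the obstruction in Theorem~\ref{thm:trees} is in general invisible in
asymptotic cones.

Finally, a symmetric space of noncompact type is isometric to a
triangulable group $AN$. If it has an irreducible factor of rank at least
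two, then the root spaces of two adjacent simple roots do not commute, and
it does not embed into $L^1$. Otherwise it embeds into a product of binary
trees. This special case answers a question in \cite{Co1}. Haettel
\cite{Ha} had shown that the spaces of the first kind are not
quasi-isometric to CAT(0) cube complexes.

We leave two questions open. The number of trees in
Theorem~\ref{thm:trees} is optimal when the $\chi_j$ are linearly
independent, because it is then the asymptotic dimension of $G$. We do not
know whether it is always optimal for the smallest possible $m$. We also do
not know whether Theorem~\ref{thm:trees} has an analogue for all amenable
groups.

\section{Outline of the proof}

\noindent{\bf Step 1:} {\em The nilpotent quotient}
\smallskip

As in \cite{Co1}, the asymptotic cone of $G/R$ embeds into that of $G$.
Theorem~\ref{thm:carnot} therefore reduces both theorems to the case that
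$G/R$ is abelian. This is done in section~\ref{sect:prelim}.

\smallskip
\noindent{\bf Step 2:} {\em Random heights}
\smallskip

Since $G$ is amenable, an embedding into a product of hyperbolic spaces can
be replaced by a random one with invariant law. We include in the random
data a height function on each factor. Its expectation is a character
$\xi$ of $G$. We show that the factor shrinks every root space whose root is
not a positive multiple of $\xi$. It follows that root spaces on different
rays commute. Invariant measures on spaces of embeddings go back to Shalom
\cite{Sh}, and the combination of horofunctions with the ergodic theorem to
Karlsson and Ledrappier \cite{KL}.

This step is section~\ref{sect:heights}.

\smallskip
\noindent{\bf Step 3:} {\em Shears}
\smallskip

It remains to exclude that the kernel of a root acts nontrivially on its
root space. Such a shear changes distances only by logarithmic amounts,
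which is less than the error in Step~2. We use instead the height at which
two descending rays separate. It forces the height function to be bounded
in probability along the shear. Then an argument modelled on the Mautner
phenomenon applies. The proof of Theorem~\ref{thm:trees} is completed in
section~\ref{sect:shears}.

\smallskip
\noindent{\bf Step 4:} {\em Random cuts}
\smallskip

To embed $N\rtimes\R$ into $L^1$, we cut each vertical line at one random
height. The binary digits of this height are chosen one after another, and
nearby lines use the same coins. The model is the theorem of Cheeger and
Kleiner \cite{CK3} on spaces with a Lipschitz light map to $\R$. See
section~\ref{sect:cuts}.

\smallskip
\noindent{\bf Step 5:} {\em Monotone cuts}
\smallskip

After averaging as in \cite{AMM} and rescaling, an embedding into $L^1$ is
given by cuts that meet each flat in a half-space. Monotone cuts were
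introduced as an obstruction in \cite{CK2} and \cite{LR}. We show in
section~\ref{sect:monotone} that each cut has one and the same normal line in
all flats, and we deduce Theorem~\ref{thm:l1}.

\section{Preliminaries}\label{sect:prelim}

\subsection{Metric spaces}

We write $|xy|$ for distances and $|g|=|eg|$ in a group. For nonnegative
functions, $A\lesssim B$ means $A\le CB+C$ for some constant $C$, and
$A\asymp B$ means $A\lesssim B\lesssim A$. Thus $f$ is a quasi-isometric
embedding if $|f(x)f(y)|\asymp|xy|$. Products carry the sum of the metrics.
The letter $C$ stands for constants that may change from line to line.

Put $(x|y)_o=\frac12(|ox|+|oy|-|xy|)$. A space is {\em $\de$-hyperbolic} if
$$(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\de$$
for all $o,x,y,z$. Its asymptotic cones embed isometrically into
$\R$-trees, and hence into $L^1$.

Here $L^1$ means $L^1(S,\nu)$ for some measure space. For separable subsets
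one can always take the unit interval. A pseudo-metric is {\em of type
$L^1$} if it is induced by a map to $L^1$. Ultraproducts of $L^1$ spaces are
$L^1$ spaces, so these pseudo-metrics form a convex cone that is closed under
pointwise limits, and an asymptotic cone of $L^1$ embeds isometrically into
$L^1$. If $\rho$ is of type $L^1$ on a countable set $X$, there is a measure
$\mu$ on the subsets of $X$, called {\em cuts}, with
\begin{equation}\label{eq:cuts}
\rho(x,y)=\mu\{E:\ E\text{ contains exactly one of }x,y\}.
\end{equation}
Indeed, if $\rho$ is induced by $f:X\to L^1(S,\nu)$, take the sets
$\{x:f(x)(s)>t\}$ with the measure $d\nu(s)\,dt$.

\subsection{Triangulable groups}\label{subsect:triang}

From now on $G$ is triangulable. The exponential map $x\mapsto e^x$ is a
diffeomorphism $\fg\to G$. We fix a norm on $\fg$ and a Cartan subalgebra
$\fh$, and put $H=\exp\fh$. The algebra $\fh$ is nilpotent, and
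$$\fg=\fh\oplus\bigoplus_\al\fg_\al,\qquad
  [\fg_\al,\fg_\be]\sub\fg_{\al+\be}\quad(\fg_0=\fh).$$
The sum runs over the {\em roots}, which are finitely many nonzero elements
of $\fh^*$. For $v\in\fh$, the operator $\ad v-\al(v)$ is nilpotent on
$\fg_\al$. Hence
\begin{equation}\label{eq:contract}
\|\Ad(e^{-v})x\|\le Ce^{-\al(v)}(1+\|v\|)^C\|x\|,\qquad x\in\fg_\al.
\end{equation}
The ideal $\fr$ is nilpotent and is generated as a Lie algebra by the root
spaces. In particular $\fg=\fh+\fr$. By a theorem of Guivarc'h \cite{Gu} and
Osin \cite{Os}, see also \cite[Section~6]{Co1},
\begin{equation}\label{eq:log}
|e^x|\asymp\log(1+\|x\|),\qquad x\in\fr.
\end{equation}

Let $\pi:G\to G/R$ be the projection, and let $\fv$ be a complement of
$\fh\cap\fr$ in $\fh$. Suppose that $G/R$ is abelian, that is,
$[\fg,\fg]=\fr$. Each $g\in G$ is uniquely $e^xe^v$ with $x\in\fr$,
$v\in\fv$. Since $\|v\|\asymp|\pi(g)|\lesssim|g|$, the triangle inequality
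and (\ref{eq:log}) give
\begin{equation}\label{eq:length}
|g|\asymp|\pi(g)|+\log(1+\|x\|).
\end{equation}
Moreover, $[\fh,\fh]\sub\fr$. By the Campbell--Hausdorff formula in $H$ and
(\ref{eq:log}), for $v,w\in\fh$ of norm $O(n)$ we have
\begin{equation}\label{eq:flat}
\text{the distance between }e^ve^w\text{ and }e^{v+w}\text{ is }O(\log n).
\end{equation}

\begin{lem}\label{lem:hom} Suppose that $G/R$ is abelian. Let
$\varphi_j:G\to G_j$ be finitely many homomorphisms onto triangulable groups,
with exponential radicals $R_j$. If $\varphi=(\varphi_j)$ is injective on $R$
and induces an injective map $G/R\to\prod G_j/R_j$, then $\varphi$ is a
quasi-isometric embedding.
\end{lem}

\begin{proof} The map $\varphi$ is Lipschitz, and $\varphi_j(R)=R_j$. Let
$g=e^xe^v$ as above. The second assumption gives
$\|v\|\lesssim|\varphi(g)|$, and so $|\varphi(e^x)|\lesssim|\varphi(g)|$.
The first assumption and (\ref{eq:log}), applied in the groups $G_j$, give
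$\log(1+\|x\|)\lesssim|\varphi(e^x)|$. Now use (\ref{eq:length}).
\end{proof}

The next lemma is well known.

\begin{lem}\label{lem:words} Let $x_1,\dots,x_p$ generate a nilpotent Lie
algebra $\fn$. There are indices $i_1,\dots,i_k$ and a constant $C$ such
that for every $x\in\fn$,
$$e^x=e^{s_1x_{i_1}}\cdots e^{s_kx_{i_k}}
  \quad\text{with}\quad|s_j|\le C(1+\|x\|).$$
\end{lem}

\begin{proof} We may assume that $\fn$ is free nilpotent on the $x_i$, with a
Euclidean norm for which the layers are orthogonal. The subgroups
$e^{\R x_i}$ generate $\exp\fn$. By Baire's theorem, some fixed word with
bounded parameters covers an open set. Hence some longer word with bounded
parameters covers all $e^x$ with $\|x\|\le1$. Apply the automorphism
$x_i\mapsto\la x_i$ with $\la=1+\|x\|$.
\end{proof}

\subsection{The nilpotent quotient}

\begin{pro}\label{pro:abelian} If $G$ embeds quasi-isometrically into $L^1$
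or into a finite product of hyperbolic spaces, then $G/R$ is abelian.
\end{pro}

\begin{proof} We follow \cite{Co1}. Define a section $s:G/R\to H$ by
$s(\pi(e^v))=e^v$ for $v\in\fv$. Let $p,q\in G/R$ have length at most $n$.
Lift a geodesic from $p$ to $q$ to a path in $H$ of length $\le C|pq|$ that
starts at $s(p)$. Its endpoint differs from $s(q)$ by an element $e^x$ with
$x\in\fh\cap\fr$. As $H$ is nilpotent, $\|x\|$ is bounded by a polynomial in
$n$. By (\ref{eq:log}),
$$C^{-1}|pq|\le|s(p)s(q)|\le C|pq|+C\log(n+2).$$
Thus an asymptotic cone of $G/R$ has a bilipschitz embedding into an
asymptotic cone of $G$, and therefore into $L^1$. By Pansu's theorem
\cite{Pan}, the former cone is the Carnot group of the graded algebra
associated with $\fg/\fr$. It is abelian by Theorem~\ref{thm:carnot}, and
hence so is $\fg/\fr$.
\end{proof}

\section{Random heights}\label{sect:heights}

In this section and the next, $f=(f_1,\dots,f_q)$ is a quasi-isometric
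embedding of $G$ into a product of $q$ spaces, each of them $\de$-hyperbolic.
By Proposition~\ref{pro:abelian}, $G/R$ is abelian.

\subsection{The invariant measure}

For a symmetric function $c:G\times G\to\R$, put
$$h(x)=c(x,x),\qquad d(x,y)=2c(x,y)-h(x)-h(y).$$
We call $h$ the {\em height}. In a tree hanging from a root, $c(x,y)$ would
be the height of the top of the segment $xy$.

Let $\Om$ be the set of tuples $\om=(c_1,\dots,c_q)$ of symmetric functions
such that, for every $i$ and all $x,y,z\in G$,
\begin{itemize}
\item[(H1)] $h_i(e)=0$ and $h_i(x)\le c_i(x,y)$;
\item[(H2)] $c_i(x,z)\le\max\{c_i(x,y),c_i(y,z)\}+\de$;
\item[(H3)] $d_i$ is a pseudo-metric, and
$\la^{-1}|xy|-\la\le\sum_id_i(x,y)\le\la|xy|+\la$.
\end{itemize}
For large $\la$, which we fix, $\Om$ contains the tuple
$c_i(x,y)=-(f_i(x)|f_i(y))_{f_i(e)}$. From (H1) we obtain
\begin{equation}\label{eq:lip}
|h_i(x)-h_i(y)|\le d_i(x,y),\qquad c_i(x,y)\le h_i(x)+d_i(x,y).
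\end{equation}
So $\Om$ is compact for pointwise convergence. The group $G$ acts on $\Om$
from the right by homeomorphisms: $\om g$ consists of the functions
$c_i(gx,gy)-h_i(g)$.

Since $G$ is solvable, it is amenable as a discrete group and preserves a
Radon probability measure $\P$ on $\Om$. We take $\P$ to be an extreme point
of the set of such measures. Then a measurable function that is almost
everywhere invariant under each $g\in G$ is almost everywhere constant.
Invariance will be used in this form:
\begin{equation}\label{eq:stat}
\text{the law of the random function }
c_i(g\,\cdot\,,g\,\cdot\,)-h_i(g)\text{ does not depend on }g.
\end{equation}

Put $\ell_i(g)=\E\,d_i(e,g)$ and $\xi_i(g)=\E\,h_i(g)$. By (\ref{eq:stat}),
$\ell_i$ is symmetric and subadditive, and $\xi_i$ is a homomorphism
$G\to\R$. It is locally bounded, hence continuous, and it vanishes on $R$.
For $v\in\fh$ we write $\xi_i(v)=\xi_i(e^v)$, so that $\xi_i\in\fh^*$. Let
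$$\fn_i=\{x\in\fr:\ \ell_i(e^{sx})=o(\log s)\text{ as }s\to+\infty\}.$$

\begin{lem}\label{lem:ideal} Each $\fn_i$ is an ideal of $\fg$, and
$\bigcap_i\fn_i=0$.
\end{lem}

\begin{proof} Choose finitely many elements of $\fn_i$ that generate the same
subalgebra as $\fn_i$. By Lemma~\ref{lem:words} and subadditivity, this
subalgebra is contained in $\fn_i$. It is $\Ad$-invariant, because
conjugation by $g$ changes $\ell_i$ by at most $2\ell_i(g)$. The last claim
follows from (H3) and (\ref{eq:log}).
\end{proof}

\subsection{One factor}

We now fix $i$ and omit it from the notation. Induction on (H2) gives two
estimates for a chain $x_0,\dots,x_n$:
\begin{align}
c(x_0,x_n)&\le\max_jc(x_j,x_{j+1})+\de\lceil\log_2n\rceil,
\label{eq:chain1}\\
c(x_0,x_n)&\le\max_j\{c(x_j,x_{j+1})+(j+1)\de\}.\label{eq:chain2}
\end{align}

\begin{lem}\label{lem:birkhoff} Let $v\in\fh$ and $b=e^v$. For each $g\in G$,
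almost surely $h(gb^n)/n\to\xi(v)$ as $n\to\pm\infty$.
\end{lem}

\begin{proof} The $h(b^n)$ are the Birkhoff sums of the bounded function
$h(b)$ for the transformation $\om\mapsto\om b$. Hence $h(b^n)/n$ converges
almost surely, to the same limit $\kappa(\om)$ in both directions, and
$\E\kappa=\xi(v)$. Also $\kappa(\om g)=\lim h(gb^n)/n$. By (\ref{eq:lip}), we
have $\kappa(\om g)=\kappa(\om)$ almost surely provided that
$|b^{-n}gb^n|=o(|n|)$ in at least one of the two directions.

For $g\in H$ this follows from (\ref{eq:flat}). For $g\in\exp\fg_\al$ it
follows from (\ref{eq:contract}) and (\ref{eq:log}), if we take a direction in
which $n\al(v)\ge0$. These elements generate $G$. So $\kappa$ is invariant,
and hence constant.
\end{proof}

\begin{lem}\label{lem:root} Let $x\in\fg_\al$. Then
$\E|h(e^{sx})|=o(\log s)$. If $\al$ is not a positive multiple of $\xi$, then
$x\in\fn$.
\end{lem}

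\begin{proof} Choose $v\in\fh$ with $\al(v)=2$. If $\al$ is not a positive
multiple of $\xi$, choose it so that also $\xi(v)\le0$. Put $b=e^v$,
$u=e^{sx}$ and $n=\lceil\log s\rceil$. By (\ref{eq:contract}),
$|b^{-n}ub^n|\le C$. So all steps of the chain
$$e,\ b,\ \dots,\ b^n,\ ub^n,\ \dots,\ ub,\ u$$
have length at most $C$. Let
$$\ep_n(g)=\max_{0\le j\le n}|h(gb^j)-h(g)-j\xi(v)|.$$
The law of $\ep_n(g)$ does not depend on $g$, and $\E\,\ep_n(g)=o(n)$ by
Lemma~\ref{lem:birkhoff} and bounded convergence. Comparing the heights of
$b^n$ and $ub^n$, we find
$$|h(u)|\le\ep_n(e)+\ep_n(u)+C.$$
This proves the first claim.

If $\xi(v)\le0$, then all points of the chain have height at most
$\ep_n(e)+2\ep_n(u)+C$. By (\ref{eq:lip}) and (\ref{eq:chain1}),
$\E\,c(e,u)=o(n)$. Since $\E\,h(u)=0$, we get $\ell(u)=2\E\,c(e,u)=o(\log s)$.
\end{proof}

\begin{pro}\label{pro:commute} If the roots $\al$, $\be$ are not positive
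multiples of each other, then $[\fg_\al,\fg_\be]=0$. Furthermore, $\fh$ is
abelian and $\fr=\bigoplus_\al\fg_\al$.
\end{pro}

\begin{proof} For every $i$, at least one of $\al$, $\be$ is not a positive
multiple of $\xi_i$. Its root space lies in the ideal $\fn_i$. Therefore
$[\fg_\al,\fg_\be]\sub\bigcap_i\fn_i=0$. It follows that the sum of the root
spaces is a subalgebra, so it equals $\fr$. Then
$[\fh,\fh]\sub\fh\cap\fr=0$.
\end{proof}

\section{Shears}\label{sect:shears}

We keep the notation of section~\ref{sect:heights} and use that $H$ is
abelian.

\subsection{Splitting heights}

Fix a factor with $\xi\ne0$, and choose $b=e^v\in H$ with $\xi(v)<-\de$. The
heights along a ray $gb^n$, $n\ge0$, almost surely tend to $-\infty$. Put
$$M(g)=\sup_{n\ge0}c(g,gb^n)-h(g),\qquad
  \si(g,g')=\limsup_{n\to+\infty}c(gb^n,g'b^n).$$
We call $\si(g,g')$ the {\em splitting height} of the two rays. It may be
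$-\infty$. By (\ref{eq:lip}), (\ref{eq:chain2}) and Lemma~\ref{lem:birkhoff},
$M(g)$ is almost surely finite. Its law does not depend on $g$.

\begin{lem}\label{lem:split} The splitting height has the following
properties.
\begin{itemize}
\item[(1)] It satisfies {\rm (H2)} and hence {\rm (\ref{eq:chain1})}.
\item[(2)] For $g\in G$ and $a\in H$, almost surely $\si(g,ga)=-\infty$.
\item[(3)] With $m=\max\{h(g)+M(g),\,h(g')+M(g')\}$, we have
$$\si(g,g')\le\max\{m,c(g,g')\}+2\de,\qquad
  c(g,g')\le\max\{m,\si(g,g')\}+2\de.$$
\item[(4)] If $w_k\to e$ and $g_k\in G$ are arbitrary, then
$\si(g_k,g_kw_k)-h(g_k)\to-\infty$ in probability.
\end{itemize}
\end{lem}

\begin{proof} Property (1) passes to the upper limit. For (2), the points
$gb^n$ and $gab^n=gb^na$ stay at bounded distance, and $h(gb^n)\to-\infty$.
For (3), apply (\ref{eq:chain1}) to the chains $gb^n,g,g',g'b^n$ and
$g,gb^n,g'b^n,g'$.

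For (4) we may assume $g_k=e$, by (\ref{eq:stat}). Fix $n$. For large $k$,
the points $b^n$ and $w_kb^n$ are at distance at most $1$. Then (3) gives
$$\si(e,w_k)=\si(b^n,w_kb^n)\le h(b^n)+\max\{M(b^n),M(w_kb^n)\}+C.$$
The two variables $M$ have a fixed law, and $h(b^n)\to-\infty$ as
$n\to\infty$.
\end{proof}

\begin{lem}\label{lem:mautner} Let $t\in\fh$ and $x,y\in\fg_\al$ satisfy
$[t,y]=x$ and $[t,x]=0$. Then $x\in\fn$.
\end{lem}

\begin{proof} Fix $s>0$ and put $u=e^{sx}$, $F=\si(e,u)$. By
Lemma~\ref{lem:split}(3), $F<+\infty$ almost surely. We claim that the event
$B=\{F>-\infty\}$ has probability zero.

Put $t_k=e^{kt}$. We first show that $h(t_k)$ is bounded above in probability
on $B$. The variable $F_k=\si(t_k,t_ku)-h(t_k)$ has the same law as $F$.
Since $t_ku=ut_k$, parts (1) and (2) of Lemma~\ref{lem:split} give
$$F-2\de\le F_k+h(t_k)\le F+2\de.$$
On $B$, therefore, $F_k$ is finite and $h(t_k)\le F-F_k+2\de$. For every $T$
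and every $k$,
\begin{equation}\label{eq:tight}
\P\big(B\cap\{h(t_k)>2T+2\de\}\big)\le\P(F>T)+\P(-\infty<F<-T).
\end{equation}
The right hand side tends to zero as $T\to\infty$.

Now put $y_k=e^{sy/k}$. Then $y_k\to e$, and
$$t_ky_kt_k^{-1}=\exp(sx+sy/k)=uw_k\quad\text{with}\quad w_k\to e.$$
Apply Lemma~\ref{lem:split}(1),(2) to the chain
$e,\ t_k,\ t_ky_k=uw_kt_k,\ uw_k,\ u$. We obtain
$$F\le\max\{\si(t_k,t_ky_k),\,\si(u,uw_k)\}+2\de.$$
By Lemma~\ref{lem:split}(4) and (\ref{eq:tight}), both terms tend to
$-\infty$ in probability on $B$. This proves the claim.

Lemma~\ref{lem:split}(3) now gives, almost surely,
$$0\le c(e,u)\le|h(u)|+\max\{M(e),M(u)\}+2\de.$$
Let $s\to\infty$. By Lemma~\ref{lem:root}, $c(e,u)/\log s\to0$ in
probability. This ratio is bounded, by (H3) and (\ref{eq:log}). Hence
$\ell(u)=2\E\,c(e,u)=o(\log s)$.
\end{proof}

\begin{pro}\label{pro:noshear} If $t\in\fh$ and $\al(t)=0$, then
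$[t,\fg_\al]=0$.
\end{pro}

\begin{proof} The operator $\ad t$ is nilpotent on $\fg_\al$. If it is not
zero there, we find $y\in\fg_\al$ with $x=[t,y]\ne0$ and $[t,x]=0$. If
$\xi_i\ne0$, then $x\in\fn_i$ by Lemma~\ref{lem:mautner}. If $\xi_i=0$, then
$x\in\fn_i$ by Lemma~\ref{lem:root}. This contradicts Lemma~\ref{lem:ideal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:trees}}

The implication (1)$\Rightarrow$(2) is trivial.

(2)$\Rightarrow$(4). Put $\fa=\fh$. Choose one linear form $\chi_j$ on each
open ray of $\fh^*$ that contains a root, and let $\fu_j$ be the sum of the
root spaces on that ray. By Proposition~\ref{pro:commute}, $\fa$ is abelian
and the $\fu_j$ are commuting ideals. By Proposition~\ref{pro:noshear},
$\ker\chi_j$ centralizes $\fu_j$. So $v\in\fa$ acts on $\fu_j$ as
$\chi_j(v)D_j$, where $D_j$ is the action of any element with $\chi_j=1$. The
eigenvalues of $D_j$ are positive.

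(4)$\Rightarrow$(3). We may assume that all $\fu_j\ne0$. The projection to
$\fu_j$ and the form $\chi_j$ define a homomorphism of $G$ onto the Heintze
group $G_j=\exp\fu_j\rtimes\R$. Together with the linear forms on $\fa$,
these homomorphisms separate points.

(3)$\Rightarrow$(1). Finitely many of the homomorphisms already separate
points. Consider one of them onto a Heintze group, with algebra
$\fu\rtimes\R$. The image of $\fh$ is nilpotent and contains an element
outside $\fu$. Such an element acts invertibly on $\fu$, so the image of
$\fh$ is one-dimensional. It follows that $\fh$ is abelian, and hence so is
$G/R$. After adding homomorphisms onto $\R$, we can apply
Lemma~\ref{lem:hom}. Thus $G$ embeds quasi-isometrically into a product of
Heintze groups and lines. Each factor embeds into a product of binary trees
by Theorem~\ref{thm:bs}.

In case (4), Lemma~\ref{lem:hom} applies to $G_1,\dots,G_m$ together with
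$\dim\fa-r$ linear forms on $\fa$. The number of trees is then
$$\sum_j(\dim\fu_j+1)+\dim\fa-r=\dim G+m-r.\eqno\qed$$

\section{Random cuts}\label{sect:cuts}

\begin{pro}\label{pro:embed} Let $G=N\rtimes\R$ be triangulable, with $N$
nilpotent and $G/R$ abelian. Then $G$ embeds quasi-isometrically into $L^1$.
\end{pro}

We write the elements of $G$ as $pa^t$ with $p\in N$, $t\in\R$. Let $d_N$ be a
left invariant Riemannian metric on $N$. It is doubling, because $N$ is
nilpotent. Put
$$d_t(p,p')=d_N(a^{-t}pa^t,\,a^{-t}p'a^t).$$
All the spaces $(N,d_t)$ are isometric, and there is $A\ge0$ with
$d_t\le e^{A|t-t'|}d_{t'}$ for all $t,t'$.

\subsection{Construction}

We use a standard random partition of $(N,d_t)$ into sets of diameter at most
$D$. Enumerate a maximal $D/4$-separated set, choose one radius uniformly in
$[D/4,D/2]$, and assign each point to the first closed ball of this radius
that contains it. By the doubling property, two points at distance $\ep$ are
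separated with probability at most $C\ep/D$.

Fix $n\ge2$, and choose $\theta$ uniformly in $[0,2^n)$. The intervals
$\theta+2^k[j,j+1)$, $j\in\Z$, are said to have {\em level} $k$, where
$0\le k\le n$. For every such interval $I$, with length $l$ and midpoint $m$,
choose independently a random partition $\cP_I$ of $(N,d_m)$ with
$D=e^{(A+1)l}$. Two points of $N$ are {\em $I$-equivalent} if they are
separated by no $\cP_J$ with $J\supset I$.

For every interval $I$ of positive level and every $I$-equivalence class, toss
an independent fair coin that points to one half of $I$. A point $p\in N$
{\em selects} intervals as follows. It selects all intervals of level $n$. If
it selects $I$, then it also selects the half of $I$ indicated by the coin of
its class. Given $\theta$ and the partitions, $p$ selects a given interval of
level $k$ with probability $2^{k-n}$.

In each interval $I$ of level $n$, the point $p$ selects exactly one interval
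of level $0$. Let $\tau(p,I)$ be its midpoint. For $t\in I$, put $F(pa^t)=1$
if $t<\tau(p,I)$, and $F(pa^t)=0$ otherwise. Then
$$\rho_n(g,g')=2^n\,\E|F(g)-F(g')|$$
is a pseudo-metric of type $L^1$ on $G$.

\subsection{Estimates}

\begin{lem}\label{lem:upper} We have $\rho_n(g,g')\le C|gg'|+C$, with $C$
independent of $n$.
\end{lem}

\begin{proof} The elements $a^t$ with $|t|\le1$ and the unit ball of $N$ form
a compact generating set of $G$. So it suffices to bound $\rho_n$ on two kinds
of pairs.

Let $g=pa^t$, $g'=pa^{t'}$ with $0\le t'-t\le1$. If $F(g)\ne F(g')$, then
$[t,t']$ contains an endpoint of an interval of level $n$, or the midpoint of
an interval of level $0$ selected by $p$. This has probability at most
$3\cdot2^{-n}$.

Let $g=pa^t$, $g'=p'a^t$ with $d_t(p,p')\le1$, and suppose $F(g)\ne F(g')$.
Inside the interval of level $n$ that contains $t$, let $I$ be the smallest
interval selected by both points. Both values of $\tau$ lie in $I$, and $t$
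lies between them. Hence $t\in I$. The points select different halves of $I$,
so they are not $I$-equivalent. Thus there is an interval $J\ni t$ that is
selected by $p$ and whose partition separates $p$ from $p'$.

If $J$ has length $l=2^k$ and midpoint $m$, then $d_m(p,p')\le e^{Al}$. So
$\cP_J$ separates the two points with probability at most $Ce^{-l}$. Therefore
$$\rho_n(g,g')\le2^n\sum_{k=0}^n2^{k-n}\,Ce^{-2^k}\le C.\qedhere$$
\end{proof}

\begin{lem}\label{lem:lower} Let $g=pa^t$, $g'=p'a^{t'}$ and $l=2^k$ with
$2\le k\le n$. If $d_t(p,p')>e^{(2A+1)l}$, then $\rho_n(g,g')\ge l/8$.
\end{lem}

\begin{proof} Let $I$ be the interval of level $k$ that contains $t$, and let
$m$ be its midpoint. Since $d_m(p,p')>e^{(A+1)l}$, the partition $\cP_I$
separates $p$ from $p'$. So the coins of $p$ for the intervals $J\sub I$ are
all different from the coins of $p'$.

Condition on $\theta$, on the partitions, and on all other coins. This
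determines $F(g')$, and it determines whether $p$ selects $I$. With
probability $\frac12\cdot2^{k-n}$, the number $t$ lies in the middle half of
$I$ and $p$ selects $I$. In that case the interval of level $0$ selected by
$p$ is uniformly distributed in $I$. It lies in the first quarter with
probability $1/4$, and then $F(g)=0$. It lies in the last quarter with
probability $1/4$, and then $F(g)=1$. Hence
$\rho_n(g,g')\ge2^n\cdot\frac12\cdot2^{k-n}\cdot\frac14$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:embed}] Let $\rho$ be the limit of
the $\rho_n$ along a nonprincipal ultrafilter. For $g=pa^t$, $g'=p'a^{t'}$, the
two lemmas give
$$\log(1+d_t(p,p'))\lesssim\rho(g,g')\lesssim|gg'|.$$
We have $g^{-1}g'=qa^{t'-t}$, where $q\in N$ and $d_N(e,q)=d_t(p,p')$. Since
$R\sub N$, we can write $q=e^xe^v$ as in (\ref{eq:length}) with both factors
in $N$. As $N$ is nilpotent, $\|x\|$ is bounded by a polynomial in
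$d_N(e,q)$. By (\ref{eq:length}),
$$|gg'|\lesssim|\pi(g)\pi(g')|+\log(1+d_t(p,p')).$$
Equip the vector space $G/R$ with an $\ell_1$ norm. Then
$\rho(g,g')+|\pi(g)\pi(g')|$ is of type $L^1$ and is $\asymp|gg'|$.
\end{proof}

\section{Monotone cuts}\label{sect:monotone}

For a line $L\sub\fh^*$, let $\fk_L$ be the subalgebra generated by the
$\fg_\al$ with $\al\notin L$. It is an ideal. Indeed, if $\al\notin L$ and
$\be\in L$, then $\al+\be\notin L$. If $L$ contains no root, then $\fk_L=\fr$.
So only finitely many different ideals occur.

\begin{pro}\label{pro:kernel} If $G$ embeds quasi-isometrically into $L^1$,
then $\bigcap_L\fk_L=0$.
\end{pro}

For the proof we fix an embedding $f:G\to L^1$ and an element
$z\in\bigcap_L\fk_L$. By Proposition~\ref{pro:abelian}, $G/R$ is abelian.

\subsection{Flats in the limit}

Take a right invariant mean on the discrete group $G$, and let $\ell(g)$ be
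the mean of the bounded function $x\mapsto\|f(xg)-f(x)\|$. Then
$\ell(g)\asymp|g|$, and $\ell(g^{-1}g')$ is a pseudo-metric of type $L^1$.

Let $\cG$ be the group of sequences $g=(g_n)_{n\ge1}$ in $G$ with
$|g_n|=O(n)$. Using a nonprincipal ultrafilter, put
$$\rho(g,g')=\lim\ell(g_n^{-1}g_n')/n.$$
This is a left invariant pseudo-metric of type $L^1$ on $\cG$.

For $v\in\fh$, let $\ov v=(e^{nv})\in\cG$. By subadditivity, the limit
$\tau(v)=\lim_{s\to\infty}\ell(e^{sv})/s$ exists, and $\tau(sv)=|s|\tau(v)$.
By (\ref{eq:flat}),
\begin{equation}\label{eq:norm}
\rho(g\ov v,g\ov w)=\tau(w-v)\qquad(g\in\cG,\ v,w\in\fh).
\end{equation}
We think of $v\mapsto g\ov v$ as a flat.

A {\em root sequence} with root $\al$ is a sequence $u=(e^{x_n})$ with
$x_n\in\fg_\al$ and $\|x_n\|\le e^{C_un}$ for some constant $C_u$. By
(\ref{eq:contract}), the flats of $g$ and $gu$ share a half-space:
\begin{equation}\label{eq:overlap}
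\rho(gu\ov v,g\ov v)=0\quad\text{if}\quad\al(v)>C_u.
\end{equation}

Let $\cK_L$ be the normal subgroup of $\cG$ formed by the sequences in
$\exp\fk_L$. By (\ref{eq:log}) and Lemma~\ref{lem:words}, each of its elements
is a finite product of root sequences with roots outside $L$. The sequence
$\zeta=(\exp(e^nz))$ lies in every $\cK_L$.

We choose a countable subgroup $\La\sub\cG$ that contains $\zeta$, is generated
by root sequences, and has the following property:
\begin{itemize}
\item[$(*)$] for every $L$, each element of $\La\cap\cK_L$ is a product of root
sequences that belong to $\La$ and have roots outside $L$.
\end{itemize}
To obtain $\La$, start with the factors of $\zeta$, adjoin the required factors
for all elements of the group generated so far, and repeat this countably many
times.

Every $g\in\La$ can be written as $km$, where $k\in\La\cap\cK_L$ and $m$ is a
product of root sequences in $\La$ with roots in $L$. Indeed, write $g$ as a
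word in root sequences, and let $m$ be the result of deleting the letters with
roots outside $L$.

\subsection{Half-spaces}

Fix a basis of $\fh$, and let $V$ be its rational span. Let $\mu$ be a measure
on the cuts of the countable set $X=\{g\ov v:\ g\in\La,\ v\in V\}$ that
represents $\rho$ as in (\ref{eq:cuts}). For a cut $E$ and $g\in\La$, put
$$E_g=\{v\in V:\ g\ov v\in E\}.$$

\begin{lem}\label{lem:halfspace} Almost every cut $E$ has the following
properties.
\begin{itemize}
\item[(1)] If $g,u\in\La$ and $u$ is a root sequence with root $\al$, then
$E_g$ and $E_{gu}$ agree on the half-space $\{\al>C_u\}$.
\item[(2)] Each $E_g$ is empty, is all of $V$, or is the trace on $V$ of an open
half-space whose boundary misses $V$.
\end{itemize}
\end{lem}

\begin{proof} Only countably many conditions are involved. Property (1) follows
from (\ref{eq:overlap}).

If $v'$ lies on the segment $vw$ in $V$, then by (\ref{eq:norm}) the triangle
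inequality for $g\ov v$, $g\ov{v'}$, $g\ov w$ is an equality. So almost no cut
separates $g\ov{v'}$ from both other points. Thus $E_g$ and its complement are
convex over $\Q$. Two polytopes with rational vertices that meet have a common
rational point. Hence the real convex hulls of the two sets are disjoint. If
both are nonempty, they lie on the two closed sides of a hyperplane.

Let $v\in V$ and let $w$ be a basis vector or its negative. The cuts that
separate $g\ov v$ from $g\,\ov{v+w/j}$ have measure $\tau(w)/j$. So almost every
cut fails to separate these points for some $j$. By convexity, every $v\in V$ is
then an interior point, relative to $V$, of $E_g$ or of its complement.
Therefore the hyperplane misses $V$.
\end{proof}

\begin{lem}\label{lem:line} Let $E$ be as in Lemma~\ref{lem:halfspace}. There is
a line $L\sub\fh^*$ such that $E_{gu}=E_g$ for all $g\in\La$ and all root
sequences $u\in\La$ with roots outside $L$.
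\end{lem}

\begin{proof} If every $E_g$ is empty or equal to $V$, the claim follows from
Lemma~\ref{lem:halfspace}(1), for any $L$. Otherwise let $E_{g_0}$ be a
half-space, bounded by a hyperplane $\Pi=\{\xi=\text{const}\}$, and put
$L=\R\xi$. Say that $g\in\La$ is {\em parallel} if $E_g$ is empty, is all of $V$,
or is bounded by a hyperplane parallel to $\Pi$. In what follows, $u\in\La$ is a
root sequence with root $\al$.

Suppose that $E_g=E_{g_0}$ and $\al\notin L$. The half-space $\{\al>C_u\}$ meets
$\Pi$ in a nonempty relatively open set. Since $E_{gu}$ agrees with $E_g$ on that
half-space, it is also bounded by $\Pi$ and lies on the same side. So
$E_{gu}=E_{g_0}$. By $(*)$, we get $E_{g_0k}=E_{g_0}$ for all $k\in\La\cap\cK_L$.

Suppose that $g$ is parallel and $\al\in L$. A hyperplane that is not parallel to
$\Pi$ meets $\{\al>C_u\}$, so it cannot bound $E_{gu}$. Hence $gu$ is parallel.

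Every element of $\La$ has the form $g_0km$, with $k$ and $m$ as in the previous
subsection. So every element of $\La$ is parallel.

Finally, let $g\in\La$ and $\al\notin L$. The sets $E_g$ and $E_{gu}$ are both
defined by conditions on $\xi$ alone. They agree on $\{\al>C_u\}$, and $\xi$ maps
this half-space onto $\R$. Hence they are equal.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:kernel}] Let $E$ and $L$ be as in
Lemma~\ref{lem:line}. Since $\zeta\in\La\cap\cK_L$, property $(*)$ gives
$E_\zeta=E_e$. In particular, $E$ does not separate $e$ from $\zeta$. This holds
for almost every cut, so $\rho(e,\zeta)=0$. By (\ref{eq:log}) and
$\ell\asymp|\cdot|$, it follows that $z=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:l1}}

(1)$\Rightarrow$(2). The quotient $G/R$ is abelian by
Proposition~\ref{pro:abelian}. Let $\al$, $\be$ be linearly independent roots.
Every line misses at least one of them, so $[\fg_\al,\fg_\be]$ lies in every
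ideal $\fk_L$. It vanishes by Proposition~\ref{pro:kernel}. Thus the $\fr_L$
commute with each other and are ideals, and $\fk_L=\sum_{L'\ne L}\fr_{L'}$. The
intersection $\fr_L\cap\fk_L$ lies in all the ideals $\fk_{L'}$, so it is zero.
Hence the sum $\fr=\sum_L\fr_L$ is direct.

(2)$\Rightarrow$(3). Let $L=\R\al$ be spanned by a root. The quotient of $G$ by
$\exp\sum_{L'\ne L}\fr_{L'}$ is triangulable, and all its roots lie in $L$. The
form $\al$ extends to a character of its Lie algebra. The kernel of this
character consists of $\ad$-nilpotent elements, so it is nilpotent by Engel's
theorem. Thus the quotient has the form $N\rtimes\R$. These quotients and the
homomorphisms onto $\R$ separate points.

(3)$\Rightarrow$(1). Finitely many of the homomorphisms separate points. Add to
them enough homomorphisms onto $\R$. By Lemma~\ref{lem:hom}, $G$ embeds
quasi-isometrically into a finite product of groups $N\rtimes\R$, each a quotient
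of $G$. Each of these is abelian modulo its exponential radical, so it embeds
into $L^1$ by Proposition~\ref{pro:embed}.
\qed

\end{document}
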